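\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rek}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator*{\res}{res}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The Deshouillers--Iwaniec conjecture]{The Deshouillers--Iwaniec conjecture for exceptional Maa{\ss} forms, and a weighted large sieve for newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

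\begin{abstract}
Let $u$ range over an orthonormal basis of the Maa{\ss} cusp forms on $\Gamma_0(q)$ with exceptional eigenvalue $\frac14-\theta_u^2$. In 1982, Deshouillers and Iwaniec conjectured that
\[
\sum_{q\le Q}\sum_u X^{4\theta_u}\Big|\sum_{n\le N}a_n\rho_u(n)\Big|^2\ll_\eps (QN)^\eps\big(Q+N+\sqrt N X\big)\sum_{n\le N}|a_n|^2
\]
for all complex numbers $a_n$, and they proved this when $a_n=1$. We prove the conjecture for arbitrary coefficients when $N\le Q^{18/25}$. We also show that enlarging the exponent $18/25$ is equivalent to improving the Kim--Sarnak bound towards Selberg's eigenvalue conjecture. The proof rests on a large sieve inequality for newforms of varying level with weights that grow with $\theta_u$. We derive it from the functional equation of Rankin--Selberg $L$-functions and positivity.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $q\ge1$ be an integer, and equip $\Gamma_0(q)\backslash\mathbb H$ with the measure $y^{-2}dx\,dy$. A Maa{\ss} cusp form $u$ on this surface is \emph{exceptional} if its Laplace eigenvalue is $\frac14-\theta_u^2$ with $\theta_u>0$. It has a Fourier expansion
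\[
u(x+iy)=\sqrt y\sum_{n\ne0}\rho_u(n)K_{\theta_u}(2\pi|n|y)e^{2\pi inx}.
\]
Let $\cB(q)$ be an orthonormal basis of Laplace eigenfunctions for the span of the exceptional forms. Let $\vartheta$ be the supremum of $\theta_u$ over all $q$ and all $u\in\cB(q)$, with $\vartheta=0$ if every $\cB(q)$ is empty. Selberg's eigenvalue conjecture states that $\vartheta=0$. Kim and Sarnak \cite[Appendix 2]{Kim} proved that $\vartheta\le7/64$.

In this paper, we study the contribution of the exceptional forms to the Kuznetsov formula, on average over the level. For $Q,N,X\ge1$ and a complex sequence $a=(a_n)_{n\le N}$, write $\|a\|^2=\sum_n|a_n|^2$ and
\begin{equation}\label{eq:S}
\mathcal S(Q,X;a)=\sum_{q\le Q}\sum_{u\in\cB(q)}X^{4\theta_u}\Big|\sum_{n\le N}a_n\rho_u(n)\Big|^2.
\end{equation}
This does not depend on the choice of the bases. The corresponding sum over a bounded part of the tempered spectrum is $O_\eps((QN)^\eps(Q+N)\|a\|^2)$. As long as \eqref{eq:S} obeys the same bound, the exceptional forms do no harm, so one wants to take $X$ as large as possible. Deshouillers and Iwaniec \cite[Theorem 6]{DI} proved that
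\begin{equation}\label{eq:DI6}
\mathcal S(Q,X;a)\ll_\eps(QN)^\eps(Q+N+NX)\|a\|^2,
\end{equation}
and they conjectured the stronger bound
\begin{equation}\label{eq:conj}
\mathcal S(Q,X;a)\ll_\eps(QN)^\eps(Q+N+\sqrt NX)\|a\|^2.
\end{equation}
For $N\le Q$, this would extend the admissible range from $X\le Q/N$ to $X\le Q/\sqrt N$. They established \eqref{eq:conj} when $a$ is the indicator function of an interval \cite[Theorem 7]{DI}. This case enters their bounds for sums of Kloosterman sums, and through these the work of Bombieri, Friedlander, and Iwaniec \cite{BFI} on primes in arithmetic progressions.

Other structured sequences have been treated since. Watt \cite{Watt} considered convolutions of smooth sequences, and Pascadi \cite{P1,P3} considered sequences with concentrated Fourier transform and phases that depend on the level. For arbitrary coefficients at a single level, Pascadi \cite{P2} and Blomer and Pascadi \cite{BP} improved the results of \cite{DI} by means of new bounds for bilinear forms with Kloosterman sums. For arbitrary coefficients and an average over the level, we know of no earlier extension of the range $X\le Q/N$. We prove the following.

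\begin{thm}\label{thm:main}
Let $Q,N,X\ge1$, and let $a=(a_n)_{n\le N}$ be any complex sequence. If $\eps>0$, then
\[
\mathcal S(Q,X;a)\ll_\eps(QN)^\eps\Big(Q+Q^{1-4\vartheta}(\sqrt NX)^{4\vartheta}+NX^{4\vartheta}\Big)\|a\|^2.
\]
\end{thm}

For $N\le Q$, the admissible range thus becomes $X\le\min\{Q/\sqrt N,(Q/N)^{16/7}\}$. Theorem \ref{thm:main} does not give \eqref{eq:conj} for all $N$, because of its last term. However, this term reflects the size of the contribution of a single exceptional form, and so we can determine exactly the exponents for which \eqref{eq:conj} is true.

\begin{cor}\label{cor:conj}
Let $0<\alpha\le1$. The bound \eqref{eq:conj} holds for all $Q,X\ge1$, all $N\le Q^\alpha$, and all sequences $a$ if and only if
\[
\vartheta\le\frac{1-\alpha}{4-2\alpha}.
\]
In particular, \eqref{eq:conj} holds unconditionally for $N\le Q^{18/25}$. It holds with an exponent larger than $18/25$ if and only if $\vartheta<7/64$, and it holds for all $N$ if and only if Selberg's conjecture is true.
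\end{cor}

Let $S(m,n;c)$ be the classical Kloosterman sum. Our next corollary shows that, for moduli $c\asymp C$ divisible by $q$, the bound supplied by Selberg's conjecture holds on average over $q\le Q$ once $Q\ge\sqrt C$.

\begin{cor}\label{cor:Kl}
Let $\varphi$ be a smooth function supported on $[1,2]$. Let $1\le M,N\le Q^{18/25}$, and let $a$ and $b$ be complex sequences supported on $(M/2,M]$ and $(N/2,N]$. If $\sqrt{MN}\le C\le Q^2$ and $\eps>0$, then
\[
\sum_{q\le Q}\Big|\sum_{m,n}a_mb_n\sum_{q\mid c}\frac{S(m,n;c)}{c}\,\varphi\Big(\frac Cc\sqrt{\frac{mn}{MN}}\Big)\Big|\ll_{\varphi,\eps}Q^{1+\eps}\|a\|\|b\|.
\]
\end{cor}

With \eqref{eq:DI6} in place of Theorem \ref{thm:main}, one obtains this only for $C\le Q^2/\sqrt{MN}$.

The proof of \eqref{eq:DI6} in \cite{DI} uses the Kuznetsov formula and a switch to the complementary divisor. We work instead with the $L$-functions of pairs of newforms. Let $\cE$ be the set of exceptional Hecke--Maa{\ss} newforms of all levels, of weight $0$ and trivial nebentypus. For $f\in\cE$, let $q_f$ be the level and $\lambda_f(n)$ the $n$-th Hecke eigenvalue. Theorem \ref{thm:main} is a consequence of the next inequality.

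\begin{thm}\label{thm:new}
Let $Q,N,Y\ge1$, and let $a=(a_n)_{n\le N}$ be any complex sequence. If $\eps>0$, then
\[
\sum_{\substack{f\in\cE\\ q_f\le Q}}Y^{2\theta_f}\Big|\sum_{n\le N}a_n\lambda_f(n)\Big|^2\ll_\eps(Q^2+NY)^{1+\eps}\|a\|^2.
\]
\end{thm}

Duke and Kowalski \cite{DK} used duality and Rankin--Selberg theory to prove large sieve inequalities in which the level varies. For a set $\cF$ of forms as in Theorem \ref{thm:new} and $Y=1$, Pascadi and Thorner \cite{PT} obtain the constant $N+Q^2|\cF|$, up to a factor $(NQ)^\eps$. They remark that their ideas should give $NY+Q^2|\cF|$ for general $Y$. The factor $|\cF|$ appears because each off-diagonal pair is estimated separately. In our proof, the off-diagonal pairs contribute nothing.

Here is the idea. The completed $L$-function $\Lambda(s,f\times g)$ has root number $+1$, so $(2s-1)\Lambda(s,f\times g)$ is odd about $s=\frac12$. Its integral against an even test function therefore vanishes unless $f=g$. On the other hand, $\Lambda(s,f\times g)$ contains the factor $\pi^{-s}\Gamma(s)\zeta(2s)$, and the product of this factor with $2s-1$ is the Mellin transform of a \emph{positive} function. Ignoring the ramified primes, we find that the sequences $\lambda_f(n)$ are orthogonal with respect to a positive weight of length about $Q^2$. Most of our work goes into preserving both the symmetry and the positivity at the ramified primes.

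Nelson \cite{Nelson} used the multiplier $2s-1$ to obtain rapidly convergent series for Petersson inner products. Here it takes the place of the cancellation of polar terms in the recursive large sieve arguments of Heath-Brown \cite{HB} and Young \cite{Young}. Lichtman and Pascadi \cite{LP} showed that Rankin--Selberg coefficients form positive semidefinite matrices, extending an inequality of Jiang, L\"u, and Wang \cite{JLW}. As in \cite{PT,W}, we pair this positivity with Li's bound \cite{Li} for the diagonal terms.

\begin{rek}
The restriction on $N$ in Corollary \ref{cor:conj} is caused by newforms of small level. For the part of \eqref{eq:S} that comes from newforms with $Q/2<q_f\le Q$, we obtain \eqref{eq:conj} for all $N\le Q^2$; see \eqref{eq:dyadic}.
\end{rek}

\section{Outline of the paper}

Section \ref{sec:L} collects the facts that we need about Rankin--Selberg $L$-functions. It includes a local study of their root numbers, conductors, and Euler factors.

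Section \ref{sec:sieve} contains the proof of Theorem \ref{thm:new}.

Section \ref{sec:background} recalls an orthonormal basis of oldforms and a consequence of the Kuznetsov formula.

Section \ref{sec:proofs} deduces Theorem \ref{thm:main} and Corollaries \ref{cor:conj} and \ref{cor:Kl}.

\section{Properties of Rankin--Selberg \texorpdfstring{$L$}{L}-functions}\label{sec:L}

The symbol $\eps$ denotes an arbitrarily small positive number, which may change from line to line. Implied constants depend at most on $\eps$ and on any parameter shown in a subscript. We write $\int_{(\sigma)}$ for the integral along the line $\Real(s)=\sigma$.

\subsection{Global properties}\label{subsec:global}

We normalize $f\in\cE$ by $\rho_f(1)=1$, so that $\rho_f(n)=\lambda_f(n)\in\mathbb R$ for $n\ge1$. The form $f$ is even or odd, and it generates a self-dual cuspidal representation $\pi_f=\otimes_v\pi_{f,v}$ of $\GL_2(\mathbb A_{\mathbb Q})$ with trivial central character. The bound $7/64$ towards the Ramanujan conjecture holds at every place \cite{Kim,BB}. Since $|\cB(q)|\ll q^{1+\eps}$ (see \cite[Chapter 11]{Iw}), we have
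\begin{equation}\label{eq:count}
|\{f\in\cE\colon q_f\le R\}|\ll R^3.
\end{equation}

Let $f,g\in\cE$ have the same parity. Let $L(s,f\times g)=\prod_pL_p(s,f\times g)$ be the Rankin--Selberg $L$-function of $\pi_f$ and $\pi_g$, and let $q_{f\times g}$ be its conductor. Its Dirichlet series converges absolutely on $\Real(s)=2$, where it is $O(1)$. The archimedean factor is
\begin{equation}\label{eq:arch}
\begin{aligned}
L_\infty(s,f\times g)&=\pi^{-2s}\prod_{\pm,\pm}\Gamma\Big(\frac{s\pm\theta_f\pm\theta_g}2\Big)\\
&=8\pi^{-s}\Gamma(s)\int_0^\infty K_{\theta_f}(2\pi y)K_{\theta_g}(2\pi y)y^s\,\frac{dy}y,
\end{aligned}
\end{equation}
where the second equality holds for $\Real(s)>\theta_f+\theta_g$ by \cite[6.576.4]{GR}. By the work of Jacquet \cite{J}, the function
\[
\Lambda(s,f\times g)=q_{f\times g}^{s/2}L_\infty(s,f\times g)L(s,f\times g)
\]
is entire if $f\neq g$. If $f=g$, its only singularities are simple poles at $0$ and $1$. It is bounded in vertical strips away from these poles, and $\Lambda(s,f\times g)=W(f\times g)\Lambda(1-s,f\times g)$, where $W(f\times g)$ is the product of the local root numbers. Li \cite[Theorem 2]{Li} proved that
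\begin{equation}\label{eq:Li}
\res_{s=1}L(s,f\times f)\ll q_f^\eps.
\end{equation}

The following fact is well known. We include a proof because our argument depends on the sign.

\begin{lem}\label{lem:sign}
If $f,g\in\cE$ have the same parity, then $W(f\times g)=1$.
\end{lem}

\begin{proof}
The archimedean parameter of $f\times g$ is a sum of four characters $|\cdot|^{\pm\theta_f\pm\theta_g}$, so the root number at infinity is $1$. Let $p$ be a prime, $\psi$ an unramified additive character of $\mathbb Q_p$, and $U$ the group of upper unipotent matrices. For $W_1$ in the $\psi$-Whittaker model of $\pi_{f,p}$, $W_2$ in the $\overline\psi$-Whittaker model of $\pi_{g,p}$, and a Schwartz function $\Phi$ on $\mathbb Q_p^2$, put
\[
\Psi(s,\Phi)=\int_{U\backslash\GL_2(\mathbb Q_p)}W_1(h)W_2(h)\Phi((0,1)h)|\det h|^s\,dh.
\]
This converges absolutely for $\Real(s)>7/32$, and the data can be chosen so that $\Psi(\frac12,\Phi)\ne0$. Since the central characters are trivial, the local functional equation \cite[\S14]{J} reads
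\[
\frac{\Psi(1-s,\Phi^*)}{L_p(1-s,f\times g)}=\epsilon_p(s,f\times g)\frac{\Psi(s,\Phi)}{L_p(s,f\times g)},\qquad\Phi^*(v)=\int_{\mathbb Q_p^2}\Phi(v')\psi(\det(v',v))\,dv'.
\]
On integrating over the center first, we see that $\Psi(\frac12,\Phi)$ depends on $\Phi$ only through the integrals $\int_{\mathbb Q_p}\Phi(tv)\,dt$ with $v\ne0$. By Fourier inversion, these integrals are the same for $\Phi$ and $\Phi^*$. Hence $\epsilon_p(\frac12,f\times g)=1$.
\end{proof}

\subsection{Positive semidefinite series}\label{subsec:psd}

Let $\cF\subseteq\cE$ be finite. We view a quantity that depends on $(f,g)\in\cF^2$ as a matrix. In particular, $1$ is the matrix whose entries all equal $1$. We write $A\succeq B$ if $A-B$ is Hermitian and positive semidefinite. For power series and Dirichlet series, this notation refers to each coefficient.

All products of such quantities are taken entry by entry. By the Schur product theorem,
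\begin{equation}\label{eq:Schur}
A\succeq B\succeq0\quad\text{and}\quad A'\succeq B'\succeq0\qquad\Longrightarrow\qquad AA'\succeq BB'\succeq0,
\end{equation}
both for matrices and for series.

\subsection{Local conductors and Euler factors}\label{subsec:local}

Fix a prime $p$, and write $n_f=\ord_pq_f$ and $n_{f,g}=\ord_pq_{f\times g}$. Let $\sigma_f$ be the Weil--Deligne representation attached to $\pi_{f,p}$. It is two-dimensional with trivial determinant. By the local Langlands correspondence \cite{Hen}, the numbers $n_f$ and $n_{f,g}$ are the conductor exponents of $\sigma_f$ and $\sigma_f\otimes\sigma_g$, and $L_p(s,f\times g)=L(s,\sigma_f\otimes\sigma_g)$.

Let $I$ be the inertia group, and let $I^t$, for $t>0$, be the ramification groups in the upper numbering. A Weil--Deligne representation $V$ with monodromy operator $\mathsf N$ has conductor exponent
\begin{equation}\label{eq:conductor}
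\dim V-\dim(\ker\mathsf N)^I+\int_0^\infty\codim V^{I^t}\,dt;
\end{equation}
see \cite{Ulmer}. A reducible representation with finite image in $\SL_2(\mathbb C)$ has the form $\chi\oplus\chi^{-1}$. This gives the following observation.
\begin{quote}
$(*)$ Two representations with finite image in $\SL_2(\mathbb C)$ are isomorphic if their tensor product has a nonzero fixed vector. In particular, a nontrivial such representation has no nonzero fixed vector.
\end{quote}
We call $\min\{n_f,2\}$ the \emph{type} of $f$ at $p$. In type $0$, the representation $\pi_{f,p}$ is unramified. In type $1$, it is an unramified twist of the Steinberg representation, and $\lambda_f(p^j)=(\eta_fp^{-1/2})^j$ with $\eta_f=\pm1$. In both cases $I$ acts trivially on $\sigma_f$. In type $2$, the group $I$ acts nontrivially, and $\lambda_f(p^j)=0$ for $j\ge1$.

We measure the drop in the conductor by the integer
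\begin{equation}\label{eq:Delta}
\Delta_p(f,g)=2n_f+2n_g-n_{f,g}.
\end{equation}

\begin{lem}\label{lem:conductor}
If $p\nmid(q_f,q_g)$, then $\Delta_p(f,g)=0$. If $p\mid(q_f,q_g)$, then $\Delta_p(f,g)\ge2$. Moreover, $\one_{\Delta_p(f,g)\ge j}\succeq0$ for every $j\ge1$.
\end{lem}

\begin{proof}
Write $\Delta_p(f,g)=2\min\{n_f,n_g\}+\Delta'(f,g)$, where $\Delta'(f,g)=2\max\{n_f,n_g\}-n_{f,g}$. If neither form has type $2$, then \eqref{eq:conductor} gives $n_{f,g}=0$ when both have type $0$, and $n_{f,g}=2$ otherwise. If only $g$ has type $2$, then $\sigma_f\otimes\sigma_g$ restricts to $\sigma_g\oplus\sigma_g$ on $I$, and $n_{f,g}=2n_g$. Thus $\Delta'(f,g)=0$ unless both forms have type $2$.

Suppose that both have type $2$. Let $s_f=\inf\{t>0\colon\sigma_f(I^t)=1\}$, so that $n_f=2+2s_f$ by $(*)$. With $V=\sigma_f\otimes\sigma_g$, let $h_0(f,g)=\dim(\ker\mathsf N)^I$, and let $h_t(f,g)=\dim V^{I^t}$ for $t>0$. By \eqref{eq:conductor},
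\begin{equation}\label{eq:Delta'}
\Delta'(f,g)=h_0(f,g)+\int_0^{\max\{s_f,s_g\}}h_t(f,g)\,dt\ge0.
\end{equation}
This proves the first two assertions. If $s_f\ne s_g$, then $\sigma_f$ and $\sigma_g$ are not isomorphic on $I$, nor on $I^t$ for any $t<\max\{s_f,s_g\}$, so \eqref{eq:Delta'} vanishes by $(*)$. Hence, for all types, $\Delta'(f,g)=0$ whenever $n_f\neq n_g$.

We claim that for any three forms,
\begin{equation}\label{eq:ultra}
\Delta_p(f_1,f_3)\ge\min\{\Delta_p(f_1,f_2),\Delta_p(f_2,f_3)\}.
\end{equation}
First suppose that the $n_{f_i}$ are not all equal. By symmetry, we may assume that $n_{f_1}\ne n_{f_2}$. If $n_{f_2}=n_{f_3}$, then $\Delta_p(f_1,f_3)=\Delta_p(f_1,f_2)$. Otherwise, the right side of \eqref{eq:ultra} is $2\min_in_{f_i}$. Either way, \eqref{eq:ultra} holds. It also holds if the $n_{f_i}$ are equal and at most $1$.

It remains to prove \eqref{eq:ultra} for $\Delta'$ when the three forms have type $2$ and a common value $s_0=s_{f_i}$. Let $t_{ij}\le s_0$ be the infimum of those $t>0$ for which $\sigma_{f_i}$ and $\sigma_{f_j}$ are isomorphic on $I^t$. By $(*)$, the integral in \eqref{eq:Delta'} for the pair $(f_i,f_j)$ equals $\int_{t_{ij}}^{s_0}h_t(f_i,f_i)\,dt$. By symmetry, we may assume that $t_{12}\ge t_{23}$. Then $t_{13}\le t_{12}$, so the integral for $(f_1,f_3)$ is at least the integral for $(f_1,f_2)$. This suffices if $h_0(f_1,f_2)=0$.

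If $h_0(f_1,f_2)>0$, then $t_{12}=0$ by $(*)$. Hence every $t_{ij}$ vanishes and the three integrals agree, so we only need \eqref{eq:ultra} for $h_0$. We may assume that $h_0(f_2,f_3)>0$, and then the three representations are isomorphic on $I$. If $I$ does not act by scalars, then all the monodromy operators vanish, and the three values of $h_0$ are equal. If $I$ acts by scalars, then $h_0(f_i,f_j)$ equals $4$ when both monodromy operators vanish and $2$ otherwise. This proves \eqref{eq:ultra}.

By \eqref{eq:ultra}, the relation $\Delta_p(f,g)\ge j$ is symmetric and transitive. Its indicator matrix therefore consists of disjoint diagonal blocks of ones, with zeros elsewhere, and so it is positive semidefinite.
\end{proof}

We now turn to the Euler factors. Write $x=p^{-s}$, and define
\[
D_p=\sum_{j\ge0}\lambda_f(p^j)\lambda_g(p^j)x^j,\qquad
E_p=\begin{cases}(1-\eta_f\eta_gx)^{-1}&\text{if $f$ and $g$ both have type $1$,}\\ L_p(s,f\times g)&\text{if $f$ and $g$ both have type $2$,}\\ 1&\text{otherwise.}\end{cases}
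\]

\begin{lem}\label{lem:Euler}
We have $D_p\succeq0$, $E_p\succeq1$, and
\begin{equation}\label{eq:Euler}
L_p(s,f\times g)=\begin{cases}(1-x^2)^{-1}D_pE_p&\text{if }p\nmid q_fq_g,\\ D_pE_p&\text{if }p\mid q_fq_g.\end{cases}
\end{equation}
\end{lem}

\begin{proof}
For two forms of type $0$, \eqref{eq:Euler} is the classical identity of Rankin and Selberg. If $f$ has type $0$ and $g$ has type $1$, both sides equal $\sum_j\lambda_f(p^j)(\eta_gp^{-1/2}x)^j$. For two forms of type $1$, both sides equal $(1-\eta_f\eta_gx/p)^{-1}(1-\eta_f\eta_gx)^{-1}$. If exactly one form has type $2$, both sides equal $1$. If both have type $2$, then $D_p=1$. This proves \eqref{eq:Euler}.

Since the Hecke eigenvalues are real, $D_p\succeq0$. The series $E_p-1$ is block diagonal with respect to the types, and the block of type $1$ is $\sum_{j\ge1}\eta_f^j\eta_g^jx^j\succeq0$. For the block of type $2$, we need $L_p(s,f\times g)\succeq0$. This is a special case of the positivity in \cite{LP}, and we verify it directly. The factor $L_p(s,f\times g)$ equals $1$ unless $f$ and $g$ belong to the same one of the following classes.
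\begin{enumerate}
\item $\sigma_f=\sigma\otimes\nu_f$, where $\sigma$ is a fixed irreducible representation of trivial determinant and $\nu_f$ is unramified with $\nu_f(p)=\pm1$. Here $L_p=(1-(\nu_f(p)\nu_g(p)x)^k)^{-1}$, where $k$ is the number of unramified self-twists of $\sigma$.
\item $\sigma_f=\chi\nu_f\oplus(\chi\nu_f)^{-1}$, where $\chi$ is a fixed unitary character with $\chi^2$ ramified and $\nu_f$ is unramified. Since $\pi_{f,p}$ is unitary, $|\nu_f(p)|=1$. Here $L_p=(1-\nu_f(p)\overline{\nu_g(p)}x)^{-1}(1-\overline{\nu_f(p)}\nu_g(p)x)^{-1}$.
\item $\sigma_f=\chi\otimes\sigma_f'$, where $\chi$ is a fixed ramified quadratic character and $\sigma_f'$ is the parameter of a unitary representation of type $0$ or $1$. Here $L_p=L(s,\sigma_f'\otimes\sigma_g')$ is given by \eqref{eq:Euler} for $\sigma_f'$ and $\sigma_g'$.
\end{enumerate}
On each class, $L_p$ is a product of positive semidefinite series. The lemma follows from \eqref{eq:Schur}.
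\end{proof}

\section{The weighted large sieve for newforms}\label{sec:sieve}

\subsection{Notation}\label{subsec:notation}

The following notation is in force throughout this section.
\begin{itemize}
\item $\delta>0$ is a small absolute constant, fixed in the proof of Lemma \ref{lem:freeze}.
\item $R\ge1$ and $T\ge R^2$. We put $r=T/R^2$ and $H=T^4$.
\item $\cF$ is a set of forms $f\in\cE$ of the same parity, with $e^{-\delta}R<q_f\le R$.
\item $w=(w_f)_{f\in\cF}$ is a complex vector. For a matrix $A$ indexed by $\cF$, we write $\|A\|$ for its operator norm and $A[w,w']=\sum_{f,g}A_{f,g}w_f\overline{w_g'}$.
\item $P_{f,g}(s)=\prod_p\sum_{j=0}^{\Delta_p(f,g)}p^{j(1/2-s)}$.
\item $B_{f,g}(s)=\zeta(2s+1)\prod_{p\mid(q_f,q_g)}(1-p^{-2s})^{-1}=\sum_{k\ge1}\beta_{f,g}(k)k^{-2s}$.
\item $B^H_{f,g}(s)=\sum_{k\le H}\beta_{f,g}(k)k^{-2s}$.
\item $Z_{f,g}(s)=(q_fq_g)^sP_{f,g}(s)L_\infty(s,f\times g)L(s,f\times g)$.
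\end{itemize}

\subsection{Main result}

We prove Theorem \ref{thm:new} in the following dual form. The weights $Y^{2\theta_f}$ will come from the growth of the Bessel functions near $y=0$.

\begin{prop}\label{prop:dual}
With the notation of Section \ref{subsec:notation}, we have
\[
\sum_{n\ge1}\int_{n/T}^\infty\Big|\sum_{f\in\cF}w_f\lambda_f(n)K_{\theta_f}(2\pi y)\Big|^2\,\frac{dy}y\ll T^{1+\eps}\|w\|^2.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:new}, assuming Proposition \ref{prop:dual}]
Take $T=Q^2+NY$. The forms with $q_f\le Q$ split into $O(\log2Q)$ sets $\cF$ as in Section \ref{subsec:notation}, each with $R\le Q$. It suffices to treat one such set. If $0<y\le2/Y$, then
\[
K_{\theta_f}(2\pi y)=\frac12\int_0^\infty e^{-\pi y(t+1/t)}t^{\theta_f}\,\frac{dt}t\ge\frac12\int_Y^{2Y}e^{-8\pi}t^{\theta_f}\,\frac{dt}t\gg Y^{\theta_f}.
\]
Therefore $k_f:=\int_{1/Y}^{2/Y}K_{\theta_f}(2\pi y)\,dy/y\gg Y^{\theta_f}$. For $n\le N$, we have $n/T\le1/Y$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:dual},
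\[
\sum_{n\le N}\Big|\sum_{f\in\cF}w_fk_f\lambda_f(n)\Big|^2\le\sum_{n\le N}\int_{1/Y}^{2/Y}\Big|\sum_{f\in\cF}w_f\lambda_f(n)K_{\theta_f}(2\pi y)\Big|^2\,\frac{dy}y\ll T^{1+\eps}\|w\|^2.
\]
The matrix $(k_f\lambda_f(n))$ has the same norm as its transpose, and the theorem follows.
\end{proof}

\subsection{Symmetry and positivity}

The factor $P_{f,g}$ allows us to replace the conductor $q_{f\times g}$ by $(q_fq_g)^2$ without losing the functional equation.

\begin{lem}\label{lem:symmetry}
If $f,g\in\cF$, then $Z_{f,g}(s)=Z_{f,g}(1-s)$.
\end{lem}

\begin{proof}
By \eqref{eq:Delta}, with $\Delta_p=\Delta_p(f,g)$, we have
\[
Z_{f,g}(s)=\Lambda(s,f\times g)\prod_pp^{\Delta_p/4}\sum_{j=0}^{\Delta_p}p^{(j-\Delta_p/2)(1/2-s)}.
\]
The substitution $j\mapsto\Delta_p-j$ shows that each sum is invariant under $s\mapsto1-s$. Now apply Lemma \ref{lem:sign}.
\end{proof}

The factors $P_{f,g}$ and $B_{f,g}$ together allow us to divide by $\zeta(2s)$ without losing positivity.

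\begin{lem}\label{lem:positivity}
Define $d_{f,g}(n)$ by
\[
\frac{L(s,f\times g)P_{f,g}(s)B_{f,g}(s)}{\zeta(2s)}=\sum_{n\ge1}\frac{d_{f,g}(n)}{n^s}.
\]
Then $d_{f,g}(n)\succeq\lambda_f(n)\lambda_g(n)$ for all $n\ge1$. Also, $\beta_{f,g}(k)\succeq0$ for all $k\ge1$.
\end{lem}

\begin{proof}
Fix a prime $p$, and write $x=p^{-s}$ and $\iota_f=\one_{p\mid q_f}$. The Euler factor of $B_{f,g}$ at $p$ is $(1-x^2/p)^{-1}(1-\iota_f\iota_gx^2)^{-1}\succeq0$. The second assertion follows from \eqref{eq:Schur}.

By \eqref{eq:Euler}, the Euler factor at $p$ of the series in the lemma is $D_pE_pG_p/(1-x^2/p)$, where
\[
G_p=\begin{cases}1&\text{if }\iota_f=\iota_g=0,\\ 1-x^2&\text{if }\iota_f\neq\iota_g,\\ \sum_{j=0}^{\Delta_p(f,g)}p^{j/2}x^j&\text{if }\iota_f=\iota_g=1.\end{cases}
\]
By Lemma \ref{lem:conductor}, the three cases are summarized by
\[
G_p=1-(\iota_f+\iota_g-2\iota_f\iota_g)x^2+\sum_{j\ge1}\one_{\Delta_p(f,g)\ge j}\,p^{j/2}x^j,
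\]
and the term $j=2$ equals $p\iota_f\iota_gx^2$. Completing the square and using Lemma \ref{lem:conductor} again, we obtain
\[
G_p-\Big(1-\frac{x^2}p\Big)=\Big(\frac{(1-p\iota_f)(1-p\iota_g)}p+2\iota_f\iota_g\Big)x^2+\sum_{\substack{j\ge1\\ j\ne2}}\one_{\Delta_p(f,g)\ge j}\,p^{j/2}x^j\succeq0.
\]
We multiply by $(1-x^2/p)^{-1}\succeq0$ to find that $G_p/(1-x^2/p)\succeq1$. Lemma \ref{lem:Euler} and \eqref{eq:Schur} now show that the Euler factor at $p$ is $\succeq D_p$. The first assertion follows from multiplicativity and \eqref{eq:Schur}.
\end{proof}

\subsection{Two weight functions}

For $t>0$, define
\[
\phi(t)=\sum_{m\ge1}(2\pi m^2t-1)e^{-\pi m^2t},\qquad\kappa(t)=\frac{t^2}{(1+t)^5}.
\]

\begin{lem}\label{lem:phi}
We have $\phi(t)>0$ for all $t>0$, and $\phi(t)\ge1/5$ for $0<t\le1$. If $\Real(s)>1/2$, then
\[
\int_0^\infty\phi(t)t^s\,\frac{dt}t=(2s-1)\pi^{-s}\Gamma(s)\zeta(2s).
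\]
\end{lem}

\begin{proof}
The Mellin transform is computed term by term. For $t\ge1$, every term of $\phi(t)$ is positive. Let $\Theta(t)=\sum_{m\in\mathbb Z}e^{-\pi m^2t}$. Since $\sqrt t\,\Theta(t)=\Theta(1/t)$, we have
\[
\phi(t)=\frac12-\sqrt t\,\frac d{dt}\big(\sqrt t\,\Theta(t)\big)=\frac12-2\pi\sum_{m\ge1}m^2t^{-3/2}e^{-\pi m^2/t}.
\]
Each term of the last sum is increasing on $(0,1]$, and $2\pi\sum_{m\ge1}m^2e^{-\pi m^2}<0.3$.
\end{proof}

The Mellin transform of $\kappa$ is
\begin{equation}\label{eq:kappa-hat}
\widehat\kappa(s)=\frac{\Gamma(s+2)\Gamma(3-s)}{24}=\widehat\kappa(1-s),\qquad-2<\Real(s)<3,
\end{equation}
and it decays exponentially as $|\mathrm{Im}(s)|\to\infty$. If $z\in\mathbb C$ and $|z|\le1$, then $\Real(e^z)\ge1/6$, so $|1+te^z|\ge(1+t)/6$. Hence, with $c_1=6^5e^2$,
\begin{equation}\label{eq:kappa-stable}
|\kappa(te^z)|\le c_1\kappa(t),\qquad t>0,\quad|z|\le1.
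\end{equation}

\subsection{Proof of Proposition \ref{prop:dual}}

For $f,g\in\cF$, define
\begin{equation}\label{eq:J}
J_{f,g}=\frac1{2\pi i}\int_{(2)}(2s-1)Z_{f,g}(s)B_{f,g}(s)B^H_{f,g}(1-s)(r^s+r^{1-s})\widehat\kappa(s)\,ds.
\end{equation}
We first use the functional equation to show that the matrix $J$ is almost diagonal.

\begin{lem}\label{lem:J}
We have $\|J\|\ll T^{1+\eps}$.
\end{lem}

\begin{proof}
Let $J'_{f,g}$ be the integral \eqref{eq:J} with $B^H_{f,g}(s)$ in place of $B_{f,g}(s)$. The numbers $\beta_{f,g}(k)$ are nonnegative, and $B_{f,g}(\sigma)\ll_\sigma R^\eps$ for each $\sigma>0$. On the line $\Real(s)=2$, we therefore have
\[
|B_{f,g}(s)-B^H_{f,g}(s)|\,|B^H_{f,g}(1-s)|\le H^{-7/2}B_{f,g}(\tfrac14)\cdot H^{5/2}B_{f,g}(\tfrac14)\ll R/H.
\]
On the same line, $|P_{f,g}(s)|\le\zeta(3/2)$, and so $Z_{f,g}(s)\ll R^4$. Thus $J_{f,g}-J'_{f,g}\ll R^5r^2/H$. By \eqref{eq:count},
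\begin{equation}\label{eq:J-J'}
\|J-J'\|\ll R^8r^2/H\le1.
\end{equation}

By Lemma \ref{lem:symmetry} and \eqref{eq:kappa-hat}, the integrand of $J'_{f,g}$ changes sign under $s\mapsto1-s$. Its integral along $\Real(s)=\frac12$ is therefore zero. We move the contour to that line. If $f\neq g$, we meet no pole, so $J'_{f,g}=0$. If $f=g$, we meet only the pole at $s=1$, so
\[
J'_{f,f}=(r+1)q_f^2\,\widehat\kappa(1)P_{f,f}(1)B^H_{f,f}(1)B^H_{f,f}(0)L_\infty(1,f\times f)\res_{s=1}L(s,f\times f).
\]
Here $B^H_{f,f}(1)$ and $L_\infty(1,f\times f)$ are $O(1)$, while
\[
P_{f,f}(1)\le\prod_{p\mid q_f}(1-p^{-1/2})^{-1}\ll R^\eps,\qquad B^H_{f,f}(0)\le H^{2\eps}B_{f,f}(\eps)\ll(RH^2)^\eps.
\]
Together with \eqref{eq:Li}, this gives $J'_{f,f}\ll T^{1+\eps}$. The lemma follows from \eqref{eq:J-J'}.
\end{proof}

Next, we expand $J$. By \eqref{eq:arch} and Lemmas \ref{lem:positivity} and \ref{lem:phi}, on the line $\Real(s)=2$ the product $(2s-1)Z_{f,g}(s)B_{f,g}(s)$ equals
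\[
8(q_fq_g)^s\Big(\sum_{n\ge1}\frac{d_{f,g}(n)}{n^s}\Big)\Big(\int_0^\infty\phi(t)t^s\,\frac{dt}t\Big)\Big(\int_0^\infty K_{\theta_f}(2\pi y)K_{\theta_g}(2\pi y)y^s\,\frac{dy}y\Big),
\]
and all three factors converge absolutely. Mellin inversion gives
\begin{multline}\label{eq:expanded}
J_{f,g}=8\sum_{n\ge1}\sum_{k\le H}\frac{d_{f,g}(n)\beta_{f,g}(k)}{k^2}\int_0^\infty\!\!\int_0^\infty\phi(t)K_{\theta_f}(2\pi y)K_{\theta_g}(2\pi y)\\
\times\Big[\kappa\Big(\frac n{rq_fq_gk^2ty}\Big)+r\kappa\Big(\frac{rn}{q_fq_gk^2ty}\Big)\Big]\frac{dt}t\frac{dy}y.
\end{multline}
Let $J^0_{f,g}$ be the right side of \eqref{eq:expanded} with $q_fq_g$ replaced by $R^2$ in both arguments of $\kappa$. The next lemma shows that this change costs at most a factor of $2$.

\begin{lem}\label{lem:freeze}
If $\delta$ is a sufficiently small absolute constant, then $J^0\succeq0$ and $\|J^0\|\le2\|J\|$.
\end{lem}

\begin{proof}
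Let $\omega$ stand for the variables $(n,k,t,y)$ together with a choice of one of the two terms in the square brackets. Then
\[
J_{f,g}=\int A_{f,g}(\omega)\,\kappa\Big(\frac{v(\omega)}{q_fq_g}\Big)d\nu(\omega),\qquad J^0_{f,g}=\int A_{f,g}(\omega)\,\kappa\Big(\frac{v(\omega)}{R^2}\Big)d\nu(\omega),
\]
where $A_{f,g}(\omega)=d_{f,g}(n)\beta_{f,g}(k)K_{\theta_f}(2\pi y)K_{\theta_g}(2\pi y)$. The function $v>0$ and the measure $\nu$ do not depend on $f$ or $g$. The measure $\nu$ is positive by Lemma \ref{lem:phi}, and $A(\omega)\succeq0$ by Lemma \ref{lem:positivity} and \eqref{eq:Schur}. Both integrals converge absolutely because $\kappa(t)\le t^{-2}$. In particular, $J^0\succeq0$.

Write $q_f=Re^{-z_f}$, so that $0\le z_f<\delta$. By \eqref{eq:kappa-stable} and Cauchy's estimates, for $|z|,|z'|<\frac12$ we have
\[
\kappa(te^{z+z'})=\sum_{j,l\ge0}\kappa_{j,l}(t)z^jz'^{\,l},\qquad\kappa_{0,0}=\kappa,\qquad|\kappa_{j,l}(t)|\le c_12^{j+l}\kappa(t).
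\]
Let $w^{(j)}=(w_fz_f^j)_{f\in\cF}$, so that $\|w^{(j)}\|\le\delta^j\|w\|$. We insert this expansion, and then apply the Cauchy--Schwarz inequality for the form $A(\omega)$ and for the measure $\nu$. This gives
\begin{align*}
\big|J[w,w]-J^0[w,w]\big|&\le c_1\sum_{j+l\ge1}2^{j+l}\int\big|A(\omega)[w^{(j)},w^{(l)}]\big|\,\kappa\Big(\frac{v(\omega)}{R^2}\Big)d\nu(\omega)\\
&\le c_1\sum_{j+l\ge1}2^{j+l}J^0[w^{(j)},w^{(j)}]^{1/2}J^0[w^{(l)},w^{(l)}]^{1/2}\\
&\le c_1\big((1-2\delta)^{-2}-1\big)\|J^0\|\|w\|^2.
\end{align*}
Fix $0<\delta<\frac12$ so that $c_1((1-2\delta)^{-2}-1)\le\frac12$. On taking $w$ to be a unit eigenvector for the largest eigenvalue of $J^0$, we obtain $\|J^0\|\le\|J\|+\frac12\|J^0\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dual}]
By Lemmas \ref{lem:J} and \ref{lem:freeze}, we have $J^0[w,w]\ll T^{1+\eps}\|w\|^2$. Since $A(\omega)\succeq0$, we may bound $J^0[w,w]$ from below by keeping only $k=1$ and the first term in the square brackets. We have $\beta_{f,g}(1)=1$ and $rR^2=T$, so Lemma \ref{lem:positivity} gives
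\[
J^0[w,w]\ge8\sum_{n\ge1}\int_0^\infty\Big|\sum_{f\in\cF}w_f\lambda_f(n)K_{\theta_f}(2\pi y)\Big|^2\Big(\int_0^\infty\phi(t)\kappa\Big(\frac n{Tty}\Big)\frac{dt}t\Big)\frac{dy}y.
\]
If $y\ge n/T$, then by Lemma \ref{lem:phi} the inner integral is at least
\[
\frac15\int_0^1\kappa\Big(\frac n{Tty}\Big)\frac{dt}t\ge\frac15\int_1^\infty\kappa(t)\,\frac{dt}t\gg1.
\]
The proposition follows.
\end{proof}

\section{Background on oldforms and Kloosterman sums}\label{sec:background}

\subsection{Oldforms}

By Atkin--Lehner theory, the span of $\cB(q)$ is the orthogonal sum, over $f\in\cE$ with $q_f\mid q$, of the spaces spanned by the functions $f(dz)$ with $d\mid q/q_f$. Let $\|f\|_q$ be the norm of $f$ on $\Gamma_0(q)\backslash\mathbb H$. Hoffstein and Lockhart \cite{HL} proved that $\|f\|_{q_f}^2\gg q_f^{1-\eps}$, and hence
\begin{equation}\label{eq:HL}
\|f\|_q^2\gg q^{1-\eps}.
\end{equation}
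We use the following basis, constructed by Blomer and Mili\'cevi\'c.

\begin{lem}[Section 5 of \cite{BM}]\label{lem:basis}
Let $f\in\cE$ and $q_f\mid q$. The span of the functions $f(dz)$ with $d\mid q/q_f$ has an orthonormal basis
\[
f^{(k)}(z)=\frac1{\|f\|_q}\sum_{d\mid k}\xi_{f,k}(d)f(dz),\qquad k\mid\frac q{q_f},
\]
in which $\xi_{f,k}(d)\ll q^\eps$.
\end{lem}

\subsection{The Kuznetsov formula}

The next lemma is the Kuznetsov formula, with the holomorphic, tempered, and continuous parts of the spectrum estimated by the spectral large sieve.

\begin{lem}[Theorems 1, 2, and 8 and Lemma 7.1 of \cite{DI}]\label{lem:Kuznetsov}
Let $\varphi$ be a smooth function supported on $[1,2]$, let $q\ge1$ be an integer, and let $M,N,V\ge1$. If $a$ and $b$ are supported on $(M/2,M]$ and $(N/2,N]$, then
\begin{multline*}
\sum_{m,n}a_mb_n\sum_{q\mid c}\frac{S(m,n;c)}c\,\varphi\Big(\frac{V\sqrt{mn}}c\Big)\ll_\varphi(MNV)^\eps\Big(1+\frac Mq\Big)^{1/2}\Big(1+\frac Nq\Big)^{1/2}\|a\|\|b\|\\
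+V^\eps\sum_{u\in\cB(q)}V^{2\theta_u}\Big|\sum_m\overline{a_m}\rho_u(m)\Big|\Big|\sum_nb_n\rho_u(n)\Big|.
\end{multline*}
\end{lem}

\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

We compute \eqref{eq:S} in the basis of Lemma \ref{lem:basis}. For $n\ge1$, the $n$-th Fourier coefficient of $f(dz)$ is $\sqrt d\,\lambda_f(n/d)$ if $d\mid n$, and it is zero otherwise. By \eqref{eq:HL}, the Cauchy--Schwarz inequality, and the divisor bound,
\[
\sum_{k\mid q/q_f}\Big|\sum_{n\le N}a_n\rho_{f^{(k)}}(n)\Big|^2\ll q^{-1+\eps}\sum_{d\mid q/q_f}d\,\Big|\sum_{n\le N/d}a_{dn}\lambda_f(n)\Big|^2.
\]
For fixed $f$ and $d$, the sum of $d/q$ over the multiples $q\le Q$ of $dq_f$ is $O(q_f^{-1}\log2Q)$. Thus
\begin{equation}\label{eq:to-new}
\mathcal S(Q,X;a)\ll Q^\eps\sum_{d\le N}\sum_{\substack{f\in\cE\\ q_f\le Q}}\frac{X^{4\theta_f}}{q_f}\Big|\sum_{n\le N/d}a_{dn}\lambda_f(n)\Big|^2.
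\end{equation}

Let $1\le R\le Q$, let $b=(b_n)_{n\le N}$ be any sequence, and put $Y=1+R^2/N$. Since $0<\theta_f\le\vartheta$, we have
\[
X^{4\theta_f}\le Y^{2\theta_f}\big(1+(X^2/Y)^{2\vartheta}\big).
\]
Theorem \ref{thm:new} therefore yields
\begin{equation}\label{eq:dyadic}
\begin{aligned}
\sum_{\substack{f\in\cE\\ R/2<q_f\le R}}\frac{X^{4\theta_f}}{q_f}\Big|\sum_{n\le N}b_n\lambda_f(n)\Big|^2&\ll\frac{(R^2+N)^{1+\eps}}R\Big(1+\Big(\frac{NX^2}{R^2+N}\Big)^{2\vartheta}\Big)\|b\|^2\\
&\ll(QN)^\eps\Big(R+R^{1-4\vartheta}(\sqrt NX)^{4\vartheta}+\frac{NX^{4\vartheta}}R\Big)\|b\|^2.
\end{aligned}
\end{equation}
We apply this in \eqref{eq:to-new} with $b_n=a_{dn}$ for $n\le N/d$ and $b_n=0$ otherwise, and with each $R=Q/2^j\ge1$. Since $1-4\vartheta>0$ and $\sum_d\sum_{n\le N/d}|a_{dn}|^2\ll N^\eps\|a\|^2$, the theorem follows.\qed

\subsection{Proof of Corollary \ref{cor:conj}}

Suppose that $\vartheta\le(1-\alpha)/(4-2\alpha)$, or equivalently that $\alpha(1-2\vartheta)\le1-4\vartheta$. If $N\le Q^\alpha$, then
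\[
NX^{4\vartheta}=N^{1-2\vartheta}(\sqrt NX)^{4\vartheta}\le Q^{1-4\vartheta}(\sqrt NX)^{4\vartheta}\le Q+\sqrt NX.
\]
Thus Theorem \ref{thm:main} implies \eqref{eq:conj}.

Conversely, suppose that \eqref{eq:conj} holds whenever $N\le Q^\alpha$, and fix $f\in\cE$. For $Q\ge q_f$, take $N=Q^\alpha$, $X=Q/\sqrt N$, and $a_n=\lambda_f(n)$. The Rankin--Selberg asymptotic gives $\|a\|^2\gg_fN$. Keeping only the term $u=f/\|f\|_{q_f}$ in \eqref{eq:S}, we find that
\[
X^{4\theta_f}N\|a\|^2\ll_f\mathcal S(Q,X;a)\ll Q^{1+\eps}\|a\|^2.
\]
On letting $Q\to\infty$ and then $\eps\to0$, we obtain $(4-2\alpha)\theta_f+\alpha\le1$. Every exceptional eigenvalue belongs to some $f\in\cE$, so $\vartheta\le(1-\alpha)/(4-2\alpha)$.

Finally, the function $(1-\alpha)/(4-2\alpha)$ is continuous and strictly decreasing on $(0,1]$. It equals $7/64$ at $\alpha=18/25$ and $0$ at $\alpha=1$. If $\vartheta=0$, then the sum \eqref{eq:S} is empty. This gives the remaining assertions.\qed

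\subsection{Proof of Corollary \ref{cor:Kl}}

We apply Lemma \ref{lem:Kuznetsov} with $V=C/\sqrt{MN}$ and sum over $q\le Q$. Since $M,N\le Q$ and $V\le Q^2$, the first term contributes $O_\varphi(Q^{1+\eps}\|a\|\|b\|)$. Let $X_1=Q/\sqrt M$ and $X_2=Q/\sqrt N$. The hypothesis $C\le Q^2$ says that $V\le X_1X_2$. By the Cauchy--Schwarz inequality and Corollary \ref{cor:conj}, the second term contributes
\[
\ll_\varphi Q^\eps\,\mathcal S(Q,X_1;\overline a)^{1/2}\mathcal S(Q,X_2;b)^{1/2}\ll Q^{1+\eps}\|a\|\|b\|.
\]
This completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{BB} V. Blomer and F. Brumley. On the Ramanujan conjecture over number fields. \emph{Ann. of Math. (2)}, 174:581--605, 2011.

\bibitem{BM} V. Blomer and D. Mili\'cevi\'c. The second moment of twisted modular $L$-functions. \emph{Geom. Funct. Anal.}, 25:453--516, 2015.

\bibitem{BP} V. Blomer and A. Pascadi. Bilinear forms with Kloosterman sums via quadratic characters. arXiv:2607.24311, 2026.

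\bibitem{BFI} E. Bombieri, J. B. Friedlander, and H. Iwaniec. Primes in arithmetic progressions to large moduli. \emph{Acta Math.}, 156:203--251, 1986.

\bibitem{DI} J.-M. Deshouillers and H. Iwaniec. Kloosterman sums and Fourier coefficients of cusp forms. \emph{Invent. Math.}, 70:219--288, 1982.

\bibitem{DK} W. Duke and E. Kowalski. A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations. \emph{Invent. Math.}, 139:1--39, 2000.

\bibitem{GR} I. S. Gradshteyn and I. M. Ryzhik. \emph{Table of integrals, series, and products}. Academic Press, seventh edition, 2007.

\bibitem{HB} D. R. Heath-Brown. A mean value estimate for real character sums. \emph{Acta Arith.}, 72:235--275, 1995.

\bibitem{Hen} G. Henniart. Une preuve simple des conjectures de Langlands pour $\mathrm{GL}(n)$ sur un corps $p$-adique. \emph{Invent. Math.}, 139:439--455, 2000.

\bibitem{HL} J. Hoffstein and P. Lockhart. Coefficients of Maass forms and the Siegel zero. \emph{Ann. of Math. (2)}, 140:161--181, 1994.

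\bibitem{Iw} H. Iwaniec. \emph{Spectral methods of automorphic forms}. American Mathematical Society, second edition, 2002.

\bibitem{J} H. Jacquet. \emph{Automorphic forms on $\mathrm{GL}(2)$. Part II}. Lecture Notes in Mathematics 278. Springer, 1972.

\bibitem{JLW} Y. Jiang, G. L\"u, and Z. Wang. Exponential sums with multiplicative coefficients without the Ramanujan conjecture. \emph{Math. Ann.}, 379:589--632, 2021.

\bibitem{Kim} H. H. Kim. Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$. \emph{J. Amer. Math. Soc.}, 16:139--183, 2003. Appendix 2 by H. H. Kim and P. Sarnak.

\bibitem{Li} X. Li. Upper bounds on $L$-functions at the edge of the critical strip. \emph{Int. Math. Res. Not. IMRN}, (4):727--755, 2010.

\bibitem{LP} J. D. Lichtman and A. Pascadi. Density theorems for $\mathrm{GL}_n$ via Rankin--Selberg $L$-functions. arXiv preprint, 2024.

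\bibitem{Nelson} P. D. Nelson. Evaluating modular forms on Shimura curves. \emph{Math. Comp.}, 84:2471--2503, 2015.

\bibitem{P1} A. Pascadi. Large sieve inequalities for exceptional Maass forms and the greatest prime factor of $n^2+1$. arXiv:2404.04239, 2024.

\bibitem{P2} A. Pascadi. Non-abelian amplification and bilinear forms with Kloosterman sums. arXiv:2511.08445, 2025.

\bibitem{P3} A. Pascadi. Sums of Kloosterman fractions and applications. arXiv:2611.34917, 2026.

\bibitem{PT} A. Pascadi and J. Thorner. Large sieves for $\mathrm{GL}_n$ and applications. arXiv:2508.14888, 2025.

\bibitem{Ulmer} D. Ulmer. Conductors of $\ell$-adic representations. \emph{Proc. Amer. Math. Soc.}, 144:2291--2299, 2016.

\bibitem{Watt} N. Watt. Kloosterman sums and a mean value for Dirichlet polynomials. \emph{J. Number Theory}, 53:179--210, 1995.

\bibitem{W} N. Wattanawanichkul. Effective correlation and decorrelation for newforms, and weak subconvexity for $L$-functions. With an appendix by J. Thorner. arXiv preprint, 2024.

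\bibitem{Young} M. P. Young. The large sieve for self-dual Eisenstein series of varying levels. arXiv:2208.03358, 2022.

\end{thebibliography}

\end{document}
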